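\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\capa}{cap}

\begin{document}
\title[Pick interpolation and Hankel forms]{Pick interpolation and Hankel forms\\ in Dirichlet spaces of the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dirichlet space, toral $2$-isometry, Pick interpolation, Hankel form, Carleson measure}

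\begin{abstract}
We study the Dirichlet space $\cD(\D^2)$ of Bera, Chavan and Ghara, whose multiplication pair is a toral $2$-isometry, and the $d$-fold tensor power $\cD_d$ of the classical Dirichlet space. For $d\ge2$, neither is a complete Pick space. We show that the theorems of Pick and Sarason nevertheless hold in both, up to a constant. Thus a single positive Pick matrix yields an interpolating multiplier, of norm at most $15$ in the case of $\cD(\D^2)$. Further, we prove a Nehari-type theorem in every dimension: a Hankel form is bounded on $\cD_d$ if and only if the mixed derivative of its symbol defines a Carleson measure. We also characterize the Carleson measures of $\cD_d$ for all $d$, by a capacitary condition and by a test on single boxes. These results rest on a factorization of inner--outer type.
\end{abstract}
\maketitle

\section{Introduction and preliminaries}

Our purpose is to bring the theorems of Pick, Sarason and Nehari to Dirichlet spaces in several variables. We write $\D$ for the unit disc, $\mathbb T$ for its boundary, $dA$ for normalized Lebesgue measure on $\D^d$, and $\|\cdot\|_2$ for the norm of $L^2(\D^d,dA)$.

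The classical Dirichlet space has two natural successors. They consist of the holomorphic functions for which the following norms are finite:
\[
\|f\|^2_{\cD(\D^2)}=\sum_{\alpha\in\mathbb Z_+^2}(\alpha_1+\alpha_2+1)|\hat f(\alpha)|^2,\qquad
\|f\|^2_{\cD_d}=\sum_{\alpha\in\mathbb Z_+^d}\prod_{j=1}^d(\alpha_j+1)\,|\hat f(\alpha)|^2 .
\]
The first is the basic member of the family $\cD(\mu_1,\mu_2)$ introduced by Bera, Chavan and Ghara \cite{BCG} to extend Richter's theory of $2$-isometries to the bidisc. Their model theory is continued in \cite{BGV}, and their question on Gleason's problem is answered in \cite{BG}. The second is the setting of the multi-parameter potential theory of \cite{AMPS,MPVZ}.

In one variable, much of the function theory of Dirichlet-type spaces flows from the complete Pick property, due to Agler (see \cite{AM}) and Shimorin \cite{Sh}. This property is lost on the bidisc (Remark~\ref{notCP}), and Agler's interpolation theorem for $H^\infty(\D^2)$ requires an infinite family of Pick matrices \cite{AM}. We shall see that for both Dirichlet spaces one matrix suffices, at the cost of a constant.

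Put $R_j=z_j\partial_j$ and $D_j=1+R_j$. For $T\subseteq\{1,\dots,d\}$, let $R_T=\prod_{j\in T}R_j$ and $D_T=\prod_{j\in T}D_j$, and let $D=D_1\cdots D_d$. The product rule reads
\begin{equation}\label{leib}
D_S(fh)=\sum_{T\subseteq S}(D_{S\setminus T}f)(R_Th).
\end{equation}
On the bidisc,let $N=1+R_1+R_2$, and let $\omega$ be the image of normalized Lebesgue measure on $\D\times\mathbb T^2$ under $(\lambda,\zeta)\mapsto\lambda\zeta$. Orthogonality of the monomials gives
\begin{equation}\label{norms}
\|f\|_{\cD(\D^2)}=\|Nf\|_{L^2(\omega)},\qquad \|f\|_{\cD_d}=\|Df\|_2
\end{equation}
for every holomorphic $f$. The following observation is our starting point.

\begin{lemma}\label{posk}
The reproducing kernel of $\cD(\D^2)$ is
\[
k(z,w)=\int_0^1\frac{ds}{1-sz_1\bar w_1-(1-s)z_2\bar w_2}.
\]
In particular, $\re k\ge 1/2$.
\end{lemma}
\begin{proof}
Expand the integrand and use $\binom{m+n}{m}\int_0^1s^m(1-s)^nds=\frac1{m+n+1}$. Finally, $\re\frac1{1-x}\ge\frac12$ for $x\in\D$.
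\end{proof}

From now on, $\cH$ stands for either $\cD(\D^2)$ (with $d=2$) or $\cD_d$, and $k_w=k(\cdot,w)$ for its kernel. The norm of a multiplier is that of the multiplication operator. An \emph{invariant subspace} is a closed subspace stable under multiplication by $z_1,\dots,z_d$. Constants implicit in $\lesssim$ and $\asymp$ depend only on $d$.

For $h=(h_l)\in\cH\otimes\ell^2$, the $\ell^2$-norm of $h(z)$ is denoted by $|h(z)|$. The product $fh$ means $(fh_l)$ if $f\in\cH$, and $\sum_lf_lh_l$ if $f\in\cH\otimes\ell^2$.

\begin{definition}
A finite positive measure $\nu$ on $\D^d$ is a \emph{Carleson measure} for $\cH$ if $\int|f|^2d\nu\le B\|f\|^2$ for some $B$ and all $f\in\cH$. The least such $B$ is written $[\nu]$. The \emph{energy} of $\nu$ is $\cE(\nu)=\iint\kappa\,d\nu\,d\nu$, where
\[
\kappa(z,w)=\re k(z,w)\ \text{ for }\cD(\D^2),\qquad
\kappa(z,w)=\prod_{j=1}^d\log\frac4{|1-z_j\bar w_j|}\ \text{ for }\cD_d .
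\]
The \emph{capacity} $\capa(E)$ of a compact set $E\subseteq\D^d$ is the supremum of $\sigma(E)^2$ over positive measures $\sigma$ on $E$ with $\cE(\sigma)\le1$.
\end{definition}

We use triangular Carleson boxes. For $x\in\D$, put $S(x)=\D$ if $|x|<1/2$, and
\[
S(x)=\{z\in\D:|z-x|\le2(|z|-|x|)\}\quad\text{if }|x|\ge1/2 .
\]
For $x\in\D^d$, put $S(x)=\prod_jS(x_j)$. By the triangle inequality,
\begin{equation}\label{trans}
x\in S(y)\quad\Longrightarrow\quad S(x)\subseteq S(y).
\end{equation}

\section{Statements of main theorems}

The first theorem replaces the inner--outer factorization.

\begin{theorem}\label{fact}
There is a constant $C_\cH$ with the following property. For each nonzero $h\in\cH\otimes\ell^2$ there exists $g\in\cH$ such that $\re g>0$, $1/g$ is a multiplier, $\|g\|\le C_\cH\|h\|$, and
\begin{equation}\label{contr}
\|fh/g\|\le\|f\|\quad\text{for all }f\in\cH\text{ and all }f\in\cH\otimes\ell^2 .
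\end{equation}
For $\cH=\cD(\D^2)$ one may take $C_\cH=15$.
\end{theorem}

Our principal results are the next two.

\begin{theorem}[A Pick--Sarason theorem]\label{pick}
The following statements hold.
\begin{enumerate}[\rm(i)]
\item Let $Z\subseteq\D^d$ and $a:Z\to\mathbb C$. If $(1-a(z)\overline{a(w)})k(z,w)$ is positive semi-definite on $Z\times Z$, then $a$ extends to a multiplier of $\cH$ of norm at most $C_\cH$.
\item Let $\mathcal L$ be a Hilbert space, $\mathcal M$ an invariant subspace of $\cH\otimes\mathcal L$, and $P$ the orthogonal projection onto $\mathcal M^\perp$. Let $X:\cH\to\mathcal M^\perp$ be a bounded operator with $X(z_jf)=P(z_jXf)$ for all $j$ and $f$. Then there is a multiplier $\Phi$ from $\cH$ to $\cH\otimes\mathcal L$, of norm at most $C_\cH\|X\|$, such that $Xf=P(f\Phi)$ for all $f\in\cH$.
\end{enumerate}
\end{theorem}

The hypothesis of (i) is necessary for an extension of norm at most $1$. So the Pick matrix determines the least norm of an interpolant, up to a factor independent of the nodes and of their number.

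For $b\in\cD_d$, the \emph{Hankel form} $T_b$ is defined on polynomials by $T_b(p,q)=\langle pq,b\rangle_{\cD_d}$. Its norm $\|T_b\|$ is the supremum of $|T_b(p,q)|$ over $\|p\|,\|q\|\le1$.

\begin{theorem}[A Nehari-type theorem]\label{hankel}
Let $d\ge1$ and $b\in\cD_d$. Then $T_b$ is bounded if and only if $|Db|^2dA$ is a Carleson measure for $\cD_d$. Moreover, $\|T_b\|^2\asymp[\,|Db|^2dA\,]$.
\end{theorem}

The last theorem makes this criterion concrete.

\begin{theorem}\label{carl}
For a finite positive measure $\nu$ on $\D^d$, consider the conditions:
\begin{enumerate}[\rm(i)]
\item $[\nu]\le B$;
\item $\nu(E)\le B\capa(E)$ for every compact $E\subseteq\D^d$;
\item $\cE(\nu|_{S(x)})\le B\nu(S(x))$ for every $x\in\D^d$.
\end{enumerate}
The best constants in {\rm(i)} and {\rm(ii)} are comparable. If $\cH=\cD_d$, they are also comparable to the best constant in {\rm(iii)}.
\end{theorem}

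For complete Pick spaces, a factorization as in Theorem~\ref{fact} is due to Jury and Martin \cite{JM}, following \cite{AHMR}. Theorem~\ref{pick}(ii) is the analogue of Sarason's theorem \cite{Sa}. Apart from the normalization of the norm, the case $d=1$ of Theorem~\ref{hankel} is the theorem of Arcozzi, Rochberg, Sawyer and Wick \cite{ARSW}; see also \cite{CO}. The corresponding problem for $H^2(\D^d)$, $d\ge2$, is listed as open in \cite{LW1}. The Hankel operators on Besov spaces of the polydisc treated in \cite{LW2} belong to a different regime, governed by growth or integrability of the symbol.

The capacitary criterion for $\cD_1$ is Stegenga's \cite{St}. Capacitary and single-box criteria, formulated with boundary sets or dyadic boxes, were obtained for $d=2$ in \cite{AMPS,AMPVZ} and for $d=3$ in \cite{MPVZ}, where the case $d\ge4$ was left open.

\begin{remark}\label{notCP}
Suppose that $k=\sum c_\alpha z^\alpha\bar w^\alpha$, with $c_0=1$, is a complete Pick kernel on $\D^d$. Then the coefficients $b_\alpha$ of $1-1/k$ are nonnegative \cite[Chapter 7]{AM}, and their sum is at most $1$. If $\sum_nc_{ne_j}=\infty$, then $\sum_nb_{ne_j}=1$, which cannot happen for two values of $j$. Hence, for $d\ge2$, no equivalent norm with orthogonal monomials makes $\cH$ a complete Pick space.
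\end{remark}

Several ingredients of the proofs are borrowed. Lemma~\ref{var} adapts the variational proof of Lozanovskii's factorization (see \cite{G}), and Lemma~\ref{sum} is a form of Rubio de Francia's iteration \cite{RdF}. Related nonlinear potential inequalities appear in \cite{KV}. The real part of a kernel is used to study Carleson measures in \cite{ARS}, and holomorphic potentials are used in \cite{CV}. Dividing a test function by a potential is an idea of Maz'ya and Verbitsky \cite{MV}, also used in \cite{ARSW,CO}. The main step here is to construct a majorant $g$ for which all the quotients $R_Tg/g$ satisfy Carleson estimates simultaneously. No maximum principle for potentials is needed.

Sections~\ref{s3}--\ref{s6} contain the proofs, and Section~\ref{s7} discusses sharpness.

\section{Proof of Theorem~\ref{fact} and a consequence}\label{s3}

We begin with three general lemmas. In quotients of nonnegative quantities, $0/0=0$ and $t/0=\infty$ for $t>0$.

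\begin{lemma}\label{var}
Let $m$ be a finite measure, $\mathcal K$ a real Hilbert space, and $J:\mathcal K\to L^1_{\mathbb R}(m)$ a bounded operator with $Je\ge1$ for some $e\in\mathcal K$. For every $0\le\psi\in L^2(m)$ there is $x\in\mathcal K$ with $Jx\ge0$, $\|x\|\le\|\psi\|_{L^2(m)}$ and
\begin{equation}\label{vi}
\int\frac{\psi^2}{Jx}\,Jy\,dm\le\langle x,y\rangle\quad\text{whenever }Jy\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Assume first that $\psi$ is bounded. On the closed cone $\{Jx\ge0\}$ consider
\[
\Xi(x)=\tfrac12\|x\|^2-\int_{\{\psi>0\}}\psi^2\log Jx\,dm\in(-\infty,\infty].
\]
This functional is convex and finite at $e$. It is coercive because $\log t\le t$. It is lower semicontinuous by Fatou's lemma, applied to $Jx-\log Jx\ge0$. So it has a minimizer $x$. Differentiating $\Xi(tx)$ at $t=1$ gives $\|x\|=\|\psi\|_{L^2(m)}$. If $Jy\ge0$ and $t>0$, then $\Xi(x+ty)\ge\Xi(x)$ says that
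\[
\frac1t\int_{\{\psi>0\}}\psi^2\log\Big(1+t\frac{Jy}{Jx}\Big)dm\le\langle x,y\rangle+\frac t2\|y\|^2 .
\]
Letting $t\downarrow0$ yields \eqref{vi}.

In general, let $F_n$ be the set of $x$ with $Jx\ge0$ and $\|x\|\le\|\psi\|_{L^2(m)}$ that satisfy \eqref{vi} with $\min(\psi,n)$ in place of $\psi$. These sets are nonempty, bounded, convex and decreasing, and they are closed by Fatou's lemma. By weak compactness they have a common point. Monotone convergence finishes the proof.
\end{proof}

\begin{lemma}\label{obst}
Let $K$ be the kernel of a Hilbert function space on $\D^d$ that contains the polynomials, and let $\cP$ be the closed convex cone generated by the functions $K_w$. Suppose that $U:\D^d\to[0,\infty)$ satisfies
\[
\sum_it_iU(w^i)\le B\Big\|\sum_it_iK_{w^i}\Big\|
\]
for all finite families of points $w^i$ and numbers $t_i\ge0$. Then there is $g\in\cP$ with $\|g\|\le B$ and $\re g\ge U$.
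\end{lemma}
\begin{proof}
Fix finitely many distinct points $w^i$. Their kernels are linearly independent, so $\frac12\|\sum t_iK_{w^i}\|^2-\sum t_iU(w^i)$ attains its minimum over $t_i\ge0$. At the minimum, $g=\sum t_iK_{w^i}$ satisfies $\re g(w^i)\ge U(w^i)$ and $\|g\|^2=\sum t_iU(w^i)\le B\|g\|$. Now use the weak compactness of $\{g\in\cP:\|g\|\le B\}$.
\end{proof}

\begin{lemma}\label{sum}
Let $V$ be a positively homogeneous, countably additive, order-preserving operator on nonnegative measurable functions, and let $\eps>0$. Suppose that $\phi_n,u_{n+1}\ge0$ and $V(\phi_n^2/u_{n+1})\le u_{n+1}$ for $n\ge0$. If $\phi=\sum_{n\ge0}\eps^n\phi_n$ and $u\ge\sum_{n\ge1}\eps^nu_n$ are finite a.e., then $V(\phi^2/u)\le\eps^{-2}u$.
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality, $\phi^2/u\le\sum_{n\ge0}\eps^{n-1}\phi_n^2/u_{n+1}$. Apply $V$.
\end{proof}

We can now treat $\cD(\D^2)$.

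\begin{proposition}\label{add}
Let $\cH=\cD(\D^2)$ and let $h\in\cH\otimes\ell^2$ have norm $1$. There is $g\in\cH$ with $\re g>0$, $\re g\ge|h|$, $\|g\|\le1+\sqrt8$ and
\[
\|fh/g\|\le(1+\sqrt8)\|f\|\quad\text{for all $f$ in $\cH$ or in }\cH\otimes\ell^2 .
\]
\end{proposition}
\begin{proof}
Put $\tilde h=(h,ih)$, so that $|h|=|\re\tilde h|$. Given points $w^j$ and numbers $t_j\ge0$, choose real unit vectors $\theta_j$ with $|h(w^j)|=\langle\re\tilde h(w^j),\theta_j\rangle$. Then
\begin{align*}
\sum_jt_j|h(w^j)|&=\re\Big\langle\tilde h,\sum_jt_jk_{w^j}\otimes\theta_j\Big\rangle\\
&\le\sqrt2\Big(\sum_{j,l}t_jt_l\langle\theta_j,\theta_l\rangle\re k(w^j,w^l)\Big)^{1/2}
\le\sqrt2\,\Big\|\sum_jt_jk_{w^j}\Big\|,
\end{align*}
because $\re k\ge0$. Lemma~\ref{obst} gives $g_0$ with $\re g_0\ge|h|$ and $\|g_0\|\le\sqrt2$.

Let $Vv(z)=\int\re k(z,w)\,v(w)\,d\omega(w)$ and $\phi_0=|Nh|+|Ng_0|$. Given $\phi_n$, apply Lemma~\ref{var} to $\cH$ as a real Hilbert space, with $m=\omega$, $J=\re$ and $\psi=\phi_n$. Call the resulting function $g_{n+1}$, and put $u_{n+1}=\re g_{n+1}$ and $\phi_{n+1}=|Ng_{n+1}|$. The choice $y=k_z$ in \eqref{vi} gives
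\[
0\le V(\phi_n^2/u_{n+1})\le u_{n+1}\quad\text{on }\D^2 .
\]
By \eqref{norms} and induction, $\|g_n\|\le1+\sqrt2$ for $n\ge1$. Set
\[
g=\sum_{n\ge0}2^{-n}g_n,\qquad u=\re g,\qquad\phi=\sum_{n\ge0}2^{-n}\phi_n .
\]
Then $\|g\|\le1+\sqrt8$, $|Nh|+|Ng|\le\phi$ and $u\ge|h|$. By the minimum principle, $u>0$. By Lemma~\ref{sum}, $V(\phi^2/u)\le4u$.

Let $d\sigma=\phi^2u^{-2}d\omega$, and let $\theta$ be a bounded real function with compact support. The arithmetic-geometric mean inequality and the symmetry of $\re k$ give
\[
\Big\|\int\theta(w)k_w\,d\sigma(w)\Big\|^2
\le\iint\re k(z,w)\,\theta(z)^2\frac{u(w)}{u(z)}\,d\sigma(w)d\sigma(z)\le4\int\theta^2d\sigma .
\]
By duality, $\int(\re f)^2d\sigma\le4\|f\|^2$. Hence $\int|f|^2d\sigma\le8\|f\|^2$ for scalar $f$, and by summation for vector-valued $f$. Finally,
\[
N\Big(\frac{fh}g\Big)=\frac{(Nf)h}g+\frac{f\,Nh}g-\frac{fh}g\,\frac{Ng}g ,
\]
so $|N(fh/g)|\le|Nf|+|f|\phi/u$. The estimate follows from \eqref{norms}.
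\end{proof}

We turn to $\cD_d$. Let $I_j$ be the operator acting in the $j$-th variable by
\[
I_jv(z)=\int_\D\frac{v(z_1,\dots,w,\dots,z_d)}{|1-z_j\bar w|}\,dA(w).
\]
Put $I_T=\prod_{j\in T}I_j$ and $I=I_1\cdots I_d$; the operator $I_\emptyset$ is the identity. These operators commute, preserve positivity, and are bounded and self-adjoint on $L^2(dA)$. In one variable, $F(z)=\int DF(w)(1-z\bar w)^{-1}dA(w)$, as one checks on monomials. Thus, for scalar or vector-valued holomorphic $F$ with $D_TF\in L^2$,
\begin{equation}\label{repr}
|F|\le I_T|D_TF| .
\end{equation}

For $z,\zeta,w\in\D$ we have $|z-w|\le|1-z\bar w|$, and hence
\[
\delta:=|1-z\bar\zeta|\le|1-z\bar w|+|1-\zeta\bar w| .
\]
Splitting $\D$ according to which of the last two terms is smaller, we get
\begin{equation}\label{conv}
\int_\D\frac{dA(w)}{|1-z\bar w||1-\zeta\bar w|}\le4\int_0^2\frac{dt}{\max(t,\delta/2)}\lesssim\log\frac4\delta .
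\end{equation}
We shall also use
\begin{equation}\label{rad}
|1-tx|\ge\max(1-t,|1-x|/2),\qquad x\in\D,\ 0\le t\le1 .
\end{equation}

The function
\[
K(z,w)=\prod_{j=1}^d\Big(3d+1+\log\frac1{1-z_j\bar w_j}\Big)
\]
is the kernel of $\cD_d$ for an equivalent norm. Each factor has real part at least $3d$ and imaginary part in $(-\pi/2,\pi/2)$. Therefore $|\arg K|\le\pi/6$ and $\re K\asymp\kappa$. From now on $\cP$ is the cone associated with this kernel. Write $tz=(t_1z_1,\dots,t_dz_d)$ for $t\in[0,1]^d$. By \eqref{rad}, $\kappa(tz,w)\lesssim\kappa(z,w)$. It follows that every nonzero $g\in\cP$ satisfies
\begin{equation}\label{cone}
\re g>0,\qquad|\arg g|\le\pi/6,\qquad\re g(tz)\lesssim\re g(z).
\end{equation}

\begin{lemma}\label{step}
For every $0\le\psi\in L^2(dA)$ there is $g\in\cP$ with $\|g\|\lesssim\|\psi\|_2$ such that $u=\re g$ satisfies
\[
I_T^2\Big(\frac{(I_{T^c}\psi)^2}u\Big)\le u\quad\text{a.e., for every }T\subseteq\{1,\dots,d\}.
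\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{var} with $\mathcal K=L^2_{\mathbb R}(dA)$ and $J=I_T$, and let $y$ range over nonnegative functions. We obtain $\chi_T$ with
\[
\|\chi_T\|_2\le\|\psi\|_2,\qquad0\le I_T(\psi^2/I_T\chi_T)\le\chi_T\quad\text{a.e.}
\]
Put $\chi=\sum_T\chi_T$. By the Cauchy--Schwarz inequality and \eqref{conv}, for $t_i\ge0$,
\[
\sum_it_iI\chi(w^i)\lesssim\|\chi\|_2\Big(\sum_{i,l}t_it_l\kappa(w^i,w^l)\Big)^{1/2}\lesssim\|\psi\|_2\Big\|\sum_it_iK_{w^i}\Big\| .
\]
So Lemma~\ref{obst} provides $g\in\cP$ with $\|g\|\lesssim\|\psi\|_2$ and $u\ge I\chi$. Cauchy--Schwarz in the variables of $T^c$ gives
\[
(I_{T^c}\psi)^2\le I_{T^c}(\psi^2/I_T\chi_T)\cdot I\chi_T\le u\,I_{T^c}(\psi^2/I_T\chi_T).
\]
Divide by $u$ and apply $I_T^2$. The result is at most $I_{T^c}I_T\chi_T\le u$.
\end{proof}

The next proposition will be used in the proofs of all our results on $\cD_d$.

\begin{proposition}\label{ten}
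For every nonzero $h\in\cD_d\otimes\ell^2$ there is $g\in\cP$ with $\|g\|\le\|h\|$ and $|h|\lesssim\re g$, such that:
\begin{enumerate}[\rm(i)]
\item $\|D(fh)/g\|_2\lesssim\|f\|$ for all $f$ in $\cD_d$ or in $\cD_d\otimes\ell^2$;
\item $\|D(g^2)/g\|_2\lesssim\|g\|$;
\item for $r\in\{1,2\}$, $\lambda\ge0$ and every holomorphic $F$,
\[
\Big\|\frac F{(g+\lambda)^r}\Big\|\lesssim\Big\|\frac{DF}{(g+\lambda)^r}\Big\|_2 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Put $g_0=h$. Given $g_n$, let $\psi_n=\sum_T|D_{T^c}R_Tg_n|$. Then $\|\psi_n\|_2\le2^d\|g_n\|$, and $|R_Tg_n|\le I_{T^c}\psi_n$ by \eqref{repr}. Let $g_{n+1}\in\cP$ be the function that Lemma~\ref{step} associates with $\psi_n$. There is $\eps>0$, depending only on $d$, such that $\eps\|g_{n+1}\|\le\frac12\|g_n\|$. Set
\[
g=\sum_{n\ge1}\eps^ng_n,\qquad u=\re g,\qquad\phi_T=\sum_{n\ge0}\eps^nI_{T^c}\psi_n .
\]
Then $g\in\cP$ and $\|g\|\le\|h\|$. By construction and Lemma~\ref{sum},
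\begin{equation}\label{key}
|R_Th|+|R_Tg|\le\phi_T,\qquad I_T^2(\phi_T^2/u)\le\eps^{-2}u\quad\text{a.e.}
\end{equation}
The case $T=\emptyset$ gives $|h|\le u/\eps$. In particular, $g\ne0$.

We claim that
\begin{equation}\label{schur}
\Big\|\frac{\phi_T}u\,I_Tv\Big\|_2\le\eps^{-1}\|v\|_2,\qquad0\le v\in L^2(dA).
\end{equation}
Let $\chi=I_T(\phi_T^2/u)$. It is finite a.e.\ by \eqref{key}, and positive a.e.\ since $\psi_0\ge|Dh|>0$ a.e. We have $(I_Tv)^2\le I_T\chi\cdot I_T(v^2/\chi)\le\eps^{-2}u\,I_T(v^2/\chi)$. Therefore
\[
\int\frac{\phi_T^2}{u^2}(I_Tv)^2dA\le\eps^{-2}\int\frac{\phi_T^2}u\,I_T(v^2/\chi)\,dA=\eps^{-2}\int v^2dA,
\]
as claimed. By \eqref{leib}, \eqref{repr} and \eqref{key}, both $|D(fh)|$ and $|D(fg)|$ are at most $\sum_T\phi_T\,I_T|Df|$. Now \eqref{schur} gives (i) and, with $f=g$, also (ii).

For (iii), put $G=g+\lambda$. By \eqref{cone}, $|G|\ge u$ and $|G(tz)|\lesssim|G(z)|$. We prove by induction on $|S|$ that
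\begin{equation}\label{ind}
\|D_S(F/G^r)\|_2\le C_{d,r}\|(D_SF)/G^r\|_2
\end{equation}
for all integers $r\ge1$ and all holomorphic $F$. In this argument the implicit constants may also depend on $r$. The case $S=\emptyset$ is trivial.

Let $j\in S$ and $S'=S\setminus\{j\}$, and assume that $W=(D_SF)/G^r$ lies in $L^2$. We have
\[
D_j\Big(\frac F{G^r}\Big)=\frac{D_jF}{G^r}-r\,\frac{F\,R_jg}{G^{r+1}} .
\]
Apply the induction hypothesis for $S'$ to both terms, and then use \eqref{leib}. This yields
\begin{equation}\label{ind2}
\|D_S(F/G^r)\|_2\lesssim\|W\|_2+\sum_{T:\,j\in T\subseteq S}\Big\|\frac{\phi_T}u\cdot\frac{D_{S\setminus T}F}{G^r}\Big\|_2 .
\end{equation}
The inverse of $D_T$ is integration over $t\in[0,1]^T$ of the values at $tz$, where $t_i=1$ for $i\notin T$. Hence
\[
\frac{|D_{S\setminus T}F(z)|}{|G(z)|^r}\le\int_{[0,1]^T}\frac{|G(tz)|^r}{|G(z)|^r}|W(tz)|\,dt\lesssim\int_{[0,1]^T}|W(tz)|\,dt\lesssim I_T|W|(z).
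\]
The last step uses the Bergman reproducing formula for the holomorphic function $W$ in the variables of $T$, together with the bound $\int_0^1|1-tx|^{-2}dt\le4/|1-x|$, which follows from \eqref{rad}. Now \eqref{schur} and \eqref{ind2} give \eqref{ind}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fact}]
For $\cD_d$, parts (i) and (iii) of Proposition~\ref{ten} give $\|fh/g\|\lesssim\|f\|$; here (iii) is applied to each coordinate of $fh$. For $\cD(\D^2)$, use Proposition~\ref{add}. Multiplying $g$ by a constant, we get \eqref{contr} and $\|g\|\le C_0\|h\|$, where $C_0=(1+\sqrt8)^2<15$ in the second case.

Fix $C_\cH>C_0$, and apply this conclusion to $h$ enlarged by one constant coordinate $\delta>0$. Then $\delta/g$ is a multiplier, and $\|g\|\le C_\cH\|h\|$ if $\delta$ is small.
\end{proof}

As a consequence, the weak product of $\cH$ with itself consists of single products.

\begin{corollary}
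If $F=\sum_lf_lh_l$ with $\sum_l\|f_l\|\|h_l\|\le1$, then $F=f_0g$ for some $f_0,g\in\cH$ with $\|f_0\|\|g\|\le C_\cH$.
\end{corollary}
\begin{proof}
Assume $F\ne0$, discard the zero terms, and rescale so that $\|f_l\|=\|h_l\|$. Take $g$ from Theorem~\ref{fact} for $h=(h_l)$, and put $f_0=F/g$.
\end{proof}

\section{Proof of Theorem~\ref{pick} and a consequence}\label{s4}

We combine Theorem~\ref{fact} with a duality argument in the tradition of \cite{Sa,DH}.

\begin{proof}[Proof of Theorem~\ref{pick}]
(ii) Assume $\|X\|=1$. Rotations act unitarily on $\cH$. So the Fej\'er means of a multiplier $\varphi$ are polynomials with bounded multiplier norms, and they converge pointwise to $\varphi$. The corresponding operators converge in the weak operator topology. The identity
\begin{equation}\label{mod}
X(\varphi f)=P(\varphi Xf),\qquad f\in\cH,
\end{equation}
holds for polynomials $\varphi$ because $\mathcal M$ is invariant. It therefore holds for all multipliers.

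Let $\mathcal A=\{\Phi\in\cH\otimes\mathcal L:P\Phi=X1\}$. Fix polynomials $p_1,\dots,p_n$ of norm $1$, and numbers $t_i\ge0$ with sum $1$. Take $g$ from Theorem~\ref{fact} for $h=(\sqrt{t_i}\,p_i)_i$, and put $\Phi=(Xg)/g$. By \eqref{mod} with $\varphi=1/g$ and $f=g$, we have $\Phi\in\mathcal A$. Applying \eqref{contr} to each coordinate of $Xg$ gives
\begin{equation}\label{avg}
\sum_it_i\|p_i\Phi\|^2\le\|Xg\|^2\le C_\cH^2 .
\end{equation}

Consider the convex set
\[
\Sigma=\{s\in\mathbb R^n:\text{some }\Phi\in\mathcal A\text{ has }\|p_i\Phi\|^2\le s_i\text{ for all }i\}.
\]
It is stable under increasing coordinates. If its closure missed $(C_\cH^2,\dots,C_\cH^2)$, a separating functional would have nonnegative coefficients $t_i$, contradicting \eqref{avg}. Hence the closed convex sets
\[
\{\Phi\in\mathcal A:\|p\Phi\|\le C_\cH+\delta\},
\]
indexed by $\delta>0$ and polynomials $p$ of norm $1$, have the finite intersection property. Those with $p=1$ are weakly compact, so there is a common point $\Phi$.

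By density of the polynomials, $\Phi$ is a multiplier of norm at most $C_\cH$. Finally, $P(p\Phi)=P(pX1)=Xp$ for every polynomial $p$.

(i) Take $\mathcal L=\mathbb C$ and $\mathcal M=\{f\in\cH:f|_Z=0\}$. The hypothesis says that $Y^*k_w=\overline{a(w)}k_w$, $w\in Z$, defines a contraction $Y$ on $\mathcal M^\perp$. The operator $X=YP$ satisfies $Xf=af$ on $Z$. Elements of $\mathcal M^\perp$ are determined by their values on $Z$, so (ii) applies to $X$. The resulting multiplier equals $X1=a$ on $Z$.
\end{proof}

\begin{corollary}
For every $a\in H^\infty(\D)$ there is a multiplier $\varphi$ of $\cD(\D^2)$, of norm at most $15\|a\|_\infty$, with $\varphi(z,z)=a(z)$ for all $z\in\D$.
\end{corollary}
\begin{proof}
By Lemma~\ref{posk}, $k$ restricts to the Szeg\H{o} kernel on the diagonal. Apply Theorem~\ref{pick}(i).
\end{proof}

\section{Proof of Theorem~\ref{hankel}}\label{s5}

For $0<\rho<1$ we write $f_\rho(z)=f(\rho z)$. This operation commutes with $D$ and is contractive on $\cD_d$.

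\begin{proof}[Proof of Theorem~\ref{hankel}]
Suppose that $B=[\,|Db|^2dA\,]$ is finite. Given polynomials $p$ and $q\ne0$, take $g$ from Proposition~\ref{ten} for $h=q$. Then
\[
|T_b(p,q)|=\Big|\int D(pq)\,\overline{Db}\,dA\Big|\le\|D(pq)/g\|_2\,\|gDb\|_2\lesssim B^{1/2}\|p\|\|q\| .
\]

Conversely, let $T_b$ be bounded and $0\ne h\in\cD_d$. Take $g$ from Proposition~\ref{ten}. Since $|g(z)|^2\lesssim\|g\|^2\kappa(z,z)$, we have $g\in L^4(dA)$. As $Db_\rho$ is bounded, there is $F\in\cD_d$ with
\[
DF=g^2Db_\rho .
\]
By Proposition~\ref{ten}(iii), $f=F/g$ satisfies $\|f\|\lesssim\|gDb_\rho\|_2<\infty$. Approximating $f_\rho$ and $g_\rho$ by their Taylor polynomials, we find
\[
|\langle F,b_\rho\rangle|=|\langle f_\rho g_\rho,b\rangle|\le\|T_b\|\|f\|\|g\|\lesssim\|T_b\|\,\|gDb_\rho\|_2\,\|h\| .
\]
On the other hand, $\re g^2\ge|g|^2/2$ by \eqref{cone}, so
\[
\re\langle F,b_\rho\rangle=\re\int g^2|Db_\rho|^2dA\ge\tfrac12\|gDb_\rho\|_2^2 .
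\]
Thus $\|hDb_\rho\|_2\lesssim\|gDb_\rho\|_2\lesssim\|T_b\|\|h\|$. Let $\rho\to1$ and apply Fatou's lemma.
\end{proof}

\section{Proof of Theorem~\ref{carl}}\label{s6}

For the box test we need a local version of \eqref{repr}. Let $\tau(x)=\prod_j(1-|x_j|)$, and put
\[
\Lambda v(z)=\int_{\{x:\,z\in S(x)\}}\frac{v(x)}{\tau(x)}\,dA(x),\qquad
\Lambda^*\sigma(x)=\frac{\sigma(S(x))}{\tau(x)} .
\]
Then $\int\Lambda v\,d\sigma=\int v\,\Lambda^*\sigma\,dA$ for $v\ge0$ and positive measures $\sigma$. If $z\in S(x)$, then $|1-z_j\bar x_j|\le4(1-|x_j|)$ for each $j$. So \eqref{conv} gives
\begin{equation}\label{en}
\|\Lambda^*\sigma\|_2^2\lesssim\cE(\sigma),
\end{equation}
where $\cE$ is the energy for $\cD_d$.

\begin{lemma}\label{local}
Put $z^*=(|z_1|z_1,\dots,|z_d|z_d)$. Then $|F(z^*)|\lesssim\Lambda|DF|(z)$ for every holomorphic $F$ and every $z\in\D^d$.
\end{lemma}
\begin{proof}
By iteration it suffices to treat $d=1$. Let $\Delta(w)$ be the disc with centre $w$ and radius $(1-|w|)/9$. The mean value inequality gives
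\[
|F(z^*)|\le\int_0^1|DF(tz^*)|\,dt\lesssim\int_0^1\int_{\Delta(tz^*)}\frac{|DF(x)|}{(1-|x|)^2}\,dA(x)\,dt .
\]
It remains to check that, for each $x$ occurring here, $z\in S(x)$ and the set $\{t:x\in\Delta(tz^*)\}$ has length $\lesssim1-|x|$. Both are clear if $|x|<1/2$.

Otherwise $w=tz^*$ satisfies $|z^*|\ge|w|\ge1/4$ and $|w-x|\lesssim1-|x|$, which gives the bound on the length. Moreover,
\[
|z-w|=|z|-|w|\ge|w|^{1/2}-|w|\ge(1-|w|)/3\ge3|x-w| .
\]
Hence $|z-x|\le\frac43(|z|-|w|)\le2(|z|-|x|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{carl}]
For a compactly supported positive measure $\sigma$, the functional $f\mapsto\int f\,d\sigma$ on $\cH$ has norm comparable to $\cE(\sigma)^{1/2}$. For $\cD_d$ this follows from $\re K\asymp\kappa$.

(i)$\Rightarrow$(ii),(iii). For compact $E$, the functional $f\mapsto\int_Ef\,d\nu$ has norm at most $(B\nu(E))^{1/2}$. So $\cE(\nu|_E)\lesssim B\nu(E)$. This gives (ii) by the definition of capacity, and (iii) by monotone convergence.

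(ii)$\Rightarrow$(i). We use a holomorphic form of Maz'ya's truncation. By Propositions~\ref{add} and~\ref{ten}, each nonzero $h\in\cH$ has a majorant $g$ with $|h|\lesssim\re g$ and $\|g\|\lesssim\|h\|$. Consequently $\int|h|\,d\sigma\lesssim\|h\|\cE(\sigma)^{1/2}$, and
\begin{equation}\label{weak}
\capa(E)\lesssim\|h\|^2\quad\text{if }|h|\ge1\text{ on }E .
\end{equation}
Fix such a pair $h,g$, and put $f_\lambda=g^2/(g+\lambda)^2$ for $\lambda>0$. Then
\[
\|f_\lambda\|^2\lesssim\int\frac{|g|^2v^2}{|g+\lambda|^4}\,dm,\qquad\text{where }\|v\|_{L^2(m)}\lesssim\|h\| .
\]
For $\cD_d$ this holds with $dm=dA$ and $v=|D(g^2)/g|$, by Proposition~\ref{ten}. For $\cD(\D^2)$ it holds with $m=\omega$ and $v=|g|+2|(R_1+R_2)g|$, by direct differentiation.

Now $|f_\lambda|\ge1/4$ where $|g|>\lambda$, and $|g+\lambda|^2\ge|g|^2+\lambda^2$. By (ii), \eqref{weak} and inner regularity,
\[
\int|g|^2d\nu=2\int_0^\infty\lambda\,\nu(|g|>\lambda)\,d\lambda\lesssim B\int_0^\infty\lambda\|f_\lambda\|^2d\lambda\lesssim B\int v^2dm\lesssim B\|h\|^2 .
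\]
Since $|h|\lesssim|g|$, this proves (i).

(iii)$\Rightarrow$(i) for $\cD_d$. Put $\psi=\Lambda^*\nu$. By \eqref{trans}, $\psi=\Lambda^*(\nu|_{S(y)})$ on $S(y)$. Thus \eqref{en} and (iii) give $\int_{S(y)}\psi^2dA\lesssim B\nu(S(y))$. In particular, $\psi\in L^2$ (take $y=0$), and
\begin{equation}\label{box}
\Lambda^*(\psi^2dA)\lesssim B\psi .
\end{equation}
Given $0\ne h\in\cD_d$, take $g$ from Proposition~\ref{ten}. The function $W=D(g^2)/g$ is holomorphic, so $\|W_\rho\|_2\le\|W\|_2\lesssim\|h\|$.

The pseudohyperbolic distance from $z_j$ to $|z_j|z_j$ is at most $1/3$. By Harnack's inequality and \eqref{cone}, $|g_\rho(z)|\lesssim|g_\rho(z^*)|$. Lemma~\ref{local} therefore gives
\begin{equation}\label{pt}
|g_\rho|^2\lesssim\Lambda|g_\rho W_\rho| .
\end{equation}
Integrating \eqref{pt} against $\psi^2dA$ and using \eqref{box}, we obtain
\[
\|g_\rho\psi\|_2^2\lesssim B\int|g_\rho W_\rho|\,\psi\,dA\lesssim B\|g_\rho\psi\|_2\|h\| .
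\]
As $g_\rho$ is bounded, the left side is finite, so $\|g_\rho\psi\|_2\lesssim B\|h\|$. Integrating \eqref{pt} against $\nu$ now gives
\[
\int|g_\rho|^2d\nu\lesssim\int|g_\rho W_\rho|\,\psi\,dA\lesssim B\|h\|^2 .
\]
Fatou's lemma and $|h|\lesssim|g|$ complete the proof.
\end{proof}

\section{Concluding remarks}\label{s7}

The space $\cD(\D^2)$ is critical for Theorem~\ref{pick}. Replace its weights by $(\alpha_1+\alpha_2+1)^s$ with $s<1$; the case $s=0$ is $H^2(\D^2)$. On the diagonal the kernel becomes $\sum_n(n+1)^{1-s}(z\bar w)^n$, which is the kernel of a weighted Bergman space with an equivalent norm. Such a space has a zero set $Z_0$ violating the Blaschke condition \cite[Chapter 4]{HKZ}.

Take $z_0\notin Z_0$. The kernel at $z_0$ is not in the closed span of the kernels at $Z_0$. So the data $0$ on $Z_0$ and $\delta$ at $z_0$ satisfy the Pick condition for small $\delta>0$, yet they have no bounded holomorphic interpolant. Thus Theorem~\ref{pick}(i) fails for $s<1$, whatever the constant.

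If $\mu_1,\mu_2$ have densities bounded above and away from zero, then the space $\cD(\mu_1,\mu_2)$ of \cite{BCG} is $\cD(\D^2)$ with an equivalent norm. Theorems~\ref{fact} and~\ref{pick} then hold for it with other constants.

Three questions are not settled here. For which other pairs $(\mu_1,\mu_2)$ does Theorem~\ref{pick} hold? Does Theorem~\ref{pick}(i) hold for $n\times n$ matrix data with a constant independent of $n$? What is the analogue of Theorem~\ref{hankel} for $\cD(\D^2)$? Our proof of that theorem uses the bound on the argument in \eqref{cone}, whereas the argument of the kernel of $\cD(\D^2)$ comes arbitrarily close to $\pm\pi/2$.

\end{document}
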